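\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\E}{\mathrm{E}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{OP}{Open Problem}
\numberwithin{equation}{section}

\title{\bf Unique continuation, and\\ the flattest points of SPDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove strong unique continuation and Sturm's theorem for the stochastic heat equation with multiplicative space-time white noise and arbitrary Lipschitz coefficients. Almost surely, the difference of two distinct solutions is asymptotic to a nonzero multiple of a heat polynomial at every point. Thus two solutions never coalesce. They meet at finitely many points at each positive time, and the number of those points never increases. This determines how flat a solution is at the zeros of its noise coefficient, where small-ball estimates give no information. Away from those zeros, we solve the two open problems of Khoshnevisan, Kim, and Mueller on exceptional flat points.
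\end{abstract}

\noindent{\it Keywords:} Stochastic heat equation, unique continuation, backward uniqueness, zero number, flat points.\\
{\it AMS 2020 subject classification:} Primary: 60H15, Secondary: 35B60, 60G17.

\section{Introduction and main results}

Let $f$ be a continuous function of time and space. The flatness of $f$ at a point is measured by how fast its oscillation decays over boxes that shrink to that point. There are two classical reasons why a function cannot be too flat. For a rough random function the reason is a small-ball estimate. This is how Chung \cite{Chung} found the flatness of Brownian motion at a typical time, and how Cs\"org\H{o} and R\'ev\'esz \cite{CR} found it at the flattest times. For a solution of a parabolic equation the reason is unique continuation. In one space dimension that theory goes back to Sturm, and has its modern form in the work of Matano \cite{Matano} and Angenent \cite{Angenent}. A nontrivial solution vanishes to finite order at each point, has finitely many zeros at each positive time, and can only lose zeros as time passes. Here we study an equation in which both mechanisms are at work.

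Let $\T=\R/(2\Z)$, let $\dot W$ be a space-time white noise on $\R_+\times\T$, and consider
\begin{equation}\label{u}
\partial_tu=\partial_x^2u+b(u)+\sigma(u)\dot W,\qquad u(0)=u_0 .
\end{equation}
The functions $b,\sigma:\R\to\R$ are Lipschitz continuous, and $u_0\in C(\T)$ is non-random.

For $b=0$, Khoshnevisan, Kim, and Mueller \cite{KKM} identified the small-ball constant of $t\mapsto u(t,x)$. They deduced a Chung-type law of the iterated logarithm, with a constant proportional to $|\sigma(u_0(x))|$, and found exceptional points at which that law fails. Related estimates are due to Athreya, Joseph, and Mueller \cite{AJM}, Chen \cite{JChen}, and Hu and Lee \cite{HL}. These works compare $u$ locally with $\sigma(u)$ times a Gaussian field. That comparison gives no lower bound on the oscillation where $\sigma(u)=0$, which is where the solution is flattest. If $\sigma$ and $b$ vanish at some level, then that level is itself a solution. The missing information is therefore the order of contact between two solutions. This question makes sense for every $\sigma$, and is the unique continuation problem for \eqref{u}. We show that:
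\begin{enumerate}
\item[(1)] The Sturm--Angenent theory holds for \eqref{u} with no further assumption on the coefficients; see Theorems \ref{th:uc} and \ref{th:sturm}.
\item[(2)] The flatness of $u$ can be classified at all points at once (Theorem \ref{th:flat}), and every conceivable Chung constant is attained on a set of full dimension (Theorem \ref{th:chung}).
\end{enumerate}
To state the results, recall the \emph{heat polynomials}
\[
Q_k(s,y)=\sum_{0\le j\le k/2}\frac{k!}{j!\,(k-2j)!}\,s^jy^{k-2j}\qquad[k=0,1,2,\ldots].
\]
The polynomial $Q_k$ solves the heat equation, $Q_k(0,y)=y^k$, and $Q_k(-1,\cdot)$ is a rescaled Hermite polynomial with $k$ simple real zeros.

\begin{theorem}\label{th:uc}
Let $u$ and $v$ solve \eqref{u} with the same noise and different initial functions. Then, with probability one, for every $(t,x)\in(0,\infty)\times\T$ there exist an integer $k=k(t,x)\ge0$ and a number $a\ne0$ such that
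\[
(u-v)(t+s,x+y)=aQ_k(s,y)+o\big((|s|^{1/2}+|y|)^k\big)\qquad\text{as }(s,y)\to(0,0).
\]
\end{theorem}

The null set depends on the two initial functions, but not on the point. Setting $s=0$ gives backward uniqueness in the following strong form.

\begin{corollary}\label{cor:bu}
With probability one, there is no time $t>0$ at which $u(t)$ and $v(t)$ agree on an arc of positive length.
\end{corollary}

The Lipschitz condition is the natural one. When $\sigma(u)=|u|^\beta$ and $\frac12<\beta<1$, nonzero solutions on the line can have compact support \cite{MP}.

Let $\cN(t)$ denote the number of points $x\in\T$ at which $u(t,x)=v(t,x)$.

\begin{theorem}\label{th:sturm}
In the setting of Theorem \ref{th:uc}, with probability one, $\cN(t)<\infty$ for all $t>0$, and
\[
\cN(t)\le\sum_{x\in\T}k(t,x)\le\cN(s)\qquad\text{whenever }0\le s<t.
\]
In particular, for every $t_0>0$ only finitely many points of $[t_0,\infty)\times\T$ have $k(t,x)\ge2$.
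\end{theorem}

When $\sigma$ is constant the noise cancels from $u-v$, and these results are Angenent's \cite{Angenent}. For multiplicative noise, the case of ordered initial data is Mueller's strict comparison theorem \cite{Mueller}. For $\sigma(u)=u$ on the line, the Green function is strictly totally positive \cite{AJRS,LW}. This controls the number of sign changes once that number is known to be finite. Backward uniqueness and unique continuation for stochastic parabolic equations have been proved by Barbu and R\"ockner \cite{BR}, Brze\'zniak and Neklyudov \cite{BN}, Liao and L\"u \cite{LL}, and Zhang \cite{Zhang}, for noises that are finite-dimensional or regular in space. We know of no earlier result of either kind for multiplicative space-time white noise.

We now return to flat points. Let $V$ solve \eqref{u} with $b=0$, $\sigma=1$, and $u_0=0$. By \cite[Proposition 2.1]{KKM}, there is a constant $\lambda_0\in(0,\infty)$ such that
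\begin{equation}\label{sb}
\log\P\Big\{\sup_{t\le\eps}|V(t,x)|\le(\eps/\phi(\eps))^{1/4}\Big\}\sim-\lambda_0\phi(\eps)\qquad\text{as }\eps\downarrow0,
\end{equation}
for every unbounded, non-increasing $\phi$ with $\phi(\eps)=O(|\log\eps|)$. Define
\[
\operatorname{osc}(t,x;\ell)=\sup\{|u(t+s,x+y)-u(t,x)|:\ |s|\le\ell^2,\ |y|\le\ell\}.
\]

\begin{theorem}\label{th:flat}
With probability one, the following hold for all $t>0$ and $x\in\T$.
\begin{enumerate}
\item[\rm(a)] $\displaystyle\liminf_{\eps\downarrow0}\Big(\frac{|\log\eps|}{\eps}\Big)^{1/4}\sup_{0\le s\le\eps}|u(t+s,x)-u(t,x)|\ge\Big(\frac{2\lambda_0}{3}\Big)^{1/4}|\sigma(u(t,x))|$.
\item[\rm(b)] Suppose that $\sigma$ has at most countably many zeros, that $b$ vanishes at each of them, and that $u_0$ is not identically equal to one of them. Then
\[
\lim_{\ell\downarrow0}\frac{\log\operatorname{osc}(t,x;\ell)}{\log\ell}
\]
exists. It equals $1/2$ if $\sigma(u(t,x))\neq0$, and is a positive integer if $\sigma(u(t,x))=0$.
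\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:chung}
Suppose that $b=0$ and that $u_0$ is Lipschitz continuous. With probability one, for every $\chi\in[0,\infty]$ and every open arc $I$ on which $\sigma(u_0)$ does not vanish, the set of $x\in I$ such that
\[
\liminf_{\eps\downarrow0}\Big(\frac{\log|\log\eps|}{\eps}\Big)^{1/4}\sup_{t\le\eps}|u(t,x)-u_0(x)|=\chi^{1/4}|\sigma(u_0(x))|
\]
has Hausdorff dimension one.
\end{theorem}

The typical value of $\chi$ is $\lambda_0$, and \cite[Theorem 1.3]{KKM} produces such points for $\chi\le\lambda_0$. Open Problem 1 of \cite{KKM} asks whether they exist for $\chi>\lambda_0$, and anticipates that they do not. Theorem \ref{th:chung} shows that they do. It also confirms the dimension conjectured in Open Problem 2 of \cite{KKM}.

The difficulty in Theorem \ref{th:uc} is that $u-v$ solves a heat equation whose potential is as rough as white noise. Dividing by a positive solution formally removes the noise. But it leaves an equation with merely H\"older coefficients, and in that class unique continuation can fail, at least in higher dimensions \cite{Miller}. We use the martingale structure instead. We expand the solution in Hermite polynomials around a given point, as Poon \cite{Poon}, Chen \cite{XYChen}, and Koch and Tataru \cite{KT} do for deterministic equations. The $k$th Hermite function has height $O(k^{-1/12})$, and for this reason white noise acts weakly across a high spectral gap. With overwhelming probability, the solution then stays in a cone where the low modes dominate. This gives a lower bound that is weaker than polynomial, but holds at all points at once. A deterministic dichotomy upgrades it to finite order of vanishing. Invariant cones come from the theory of inertial manifolds \cite{MS}; a related control of frequencies, for spatially smooth noise, is due to Hairer and Rosati \cite{HR}.

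Our method leaves two questions unanswered, even for $\sigma(u)=u$ and $b=0$.

\begin{OP}
Does Theorem \ref{th:uc} hold off a single null set for all pairs of initial functions?
\end{OP}

\begin{OP}
Is $k(t,x)\le2$ at every point?
\end{OP}

Throughout, functions on $\T$ are also viewed as periodic functions on $\R$. We write
\[
G_t(x)=(4\pi t)^{-1/2}\e^{-x^2/(4t)},\qquad p_t(x)=\sum_{n\in\Z}G_t(x+2n),
\]
and $P_t$ for convolution with $p_t$ on $\T$. The filtration is $\{\F_t\}$, and $\|\cdot\|_m$ is the norm of $L^m(\Omega)$. We use the standard theory of \eqref{u} from Walsh \cite{Walsh}. In particular, solutions are unique and continuous, and have locally bounded moments. Their increments are $O(|t-s|^{1/4}+|x-y|^{1/2})$ in every $L^m(\Omega)$, locally uniformly at positive times.

Section \ref{sec:linear} gives pathwise estimates for the linear equation solved by $u-v$. Section \ref{sec:avg} contains the probabilistic lower bound. Sections \ref{sec:blowup}--\ref{sec:chung} prove the four theorems in order.

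\section{The linear equation}\label{sec:linear}

Let $w=u-v$. Define $c=(b(u)-b(v))/w$ and $g=(\sigma(u)-\sigma(v))/w$, with $c=g=0$ where $w=0$. Then
\begin{equation}\label{w}
w(t,x)=P_tw_0(x)+\int_{(0,t)\times\T}p_{t-r}(x-z)\,w(r,z)\,\Lambda(\d r\,\d z),
\end{equation}
where $\Lambda(\d r\,\d z)=g(r,z)W(\d r\,\d z)+c(r,z)\,\d r\,\d z$. Sections \ref{sec:linear}--\ref{sec:sturm} use only that $c$ and $g$ are predictable and bounded by a constant $L$, and that $w_0\in C(\T)$ is non-random and not identically zero. Thus Theorems \ref{th:uc} and \ref{th:sturm} hold for every such linear equation.

\begin{proposition}\label{pr:Z}
There are random, continuous, strictly positive kernels $Z_{s,t}(x,y)$ on $\T^2$, indexed by dyadic rationals $0\le s<t$ and not depending on $w_0$, such that almost surely:
\begin{enumerate}
\item[\rm(a)] As integral operators, $Z_{s,t}=Z_{r,t}Z_{s,r}$ for $s<r<t$, and $w(t)=Z_{s,t}w(s)$.
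\item[\rm(b)] For every $T>0$ there is a finite random $C$ such that
\[
\Big|\log\frac{Z_{s,t}(x,y)}{p_{t-s}(x-y)}\Big|\le C(t-s)^{1/5}\qquad\text{for all $x,y\in\T$ and $s<t\le T$.}
\]
\end{enumerate}
\end{proposition}

Since $w$ is continuous, the proposition implies that, with another random constant $C$,
\begin{equation}\label{mvp}
|w(t)-P_{t-s}w(s)|\le C(t-s)^{1/5}P_{t-s}|w(s)|\qquad\text{for all real $0\le s<t\le T$.}
\end{equation}

The proof expands the kernel along a Brownian bridge, as is done for constant $g$ in \cite{AJRS}. Fix $s<t\le T$ and let $h=t-s$. For a square-integrable, non-random function $\varphi$ of $s<r_1<\cdots<r_n<t$ and $z_1,\ldots,z_n\in\T$, let $I_n(\varphi)$ be its $n$-fold iterated integral against $\Lambda$. Repeated use of the Burkholder--Davis--Gundy and Minkowski inequalities gives $\|I_n(\varphi)\|_m\le C_m^n\|\varphi\|_{L^2}$. Define
\[
\beta_n^{x,y}=\frac{p_{t-r_n}(x-z_n)\,p_{r_n-r_{n-1}}(z_n-z_{n-1})\cdots p_{r_1-s}(z_1-y)}{p_h(x-y)},
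\qquad Y_{s,t}(x,y)=\sum_{n\ge1}I_n(\beta_n^{x,y}).
\]

\begin{lemma}\label{lem:Y}
Let $m\ge2$ and $d=|x-x'|+|y-y'|$. Then, with $C=C(m,L,T)$,
\[
\|Y_{s,t}(x,y)\|_m\le Ch^{1/4},\qquad\|Y_{s,t}(x,y)-Y_{s,t}(x',y')\|_m\le Ch^{1/4}(d/h)^{1/8}.
\]
\end{lemma}

\begin{proof}
Let $\Delta_0,\ldots,\Delta_n$ be the successive gaps between $s,r_1,\ldots,r_n,t$. As a function of $z$, $\beta_n^{x,y}$ is the $n$-point density of a Brownian bridge on $\T$. Each transition density of that bridge is a mixture of wrapped normal densities with a common variance, and the product of the $n$ variances is $2^n\prod_i\Delta_i/h$. Therefore
\[
\int_{\T^n}(\beta_n^{x,y})^2\,\d z\le\sup_z\beta_n^{x,y}\le C^n\Big(h\Big/\prod_{i=0}^n\Delta_i\Big)^{1/2}.
\]
Dirichlet's integral gives $\|\beta_n^{x,y}\|_{L^2}^2\le C^nh^{n/2}/\Gamma(\frac{n+1}2)$, and the first bound follows by summation.

Next, $|\partial_x\log p_r|\le C/r$ for $r\le T$. Also, $|\alpha-\alpha'|\le(\alpha+\alpha')|\log(\alpha/\alpha')|^{1/8}$ for all $\alpha,\alpha'>0$. Hence
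\[
|\beta_n^{x,y}-\beta_n^{x',y'}|\le C(\beta_n^{x,y}+\beta_n^{x',y'})\,d^{1/8}\big(\Delta_0^{-1/8}+\Delta_n^{-1/8}\big).
\]
The squared $L^2$ norm of the right side is at most $C^nd^{1/4}h^{n/2-1/4}/\Gamma(\frac{n+1}2-\frac14)$. Sum again to finish.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:Z}]
Take a version of $Y_{s,t}$ that is continuous in $(x,y)$, and set $Z_{s,t}(x,y)=p_h(x-y)(1+Y_{s,t}(x,y))$. Let $\varphi$ be an $\F_s$-measurable function with bounded moments. Picard iteration and the stochastic Fubini theorem show that $Z_{s,t}\varphi$ is the value at time $t$ of the solution of \eqref{w} started from $\varphi$ at time $s$. Uniqueness then gives (a).

Apply Lemma \ref{lem:Y} and Kolmogorov's continuity theorem on each of $O(h^{-2})$ squares of side $h$. This gives $\E\sup_{\T^2}|Y_{s,t}|^{100}\le Ch^{23}$, whence $\P\{\sup_{\T^2}|Y_{s,t}|>h^{1/5}\}\le Ch^3$. By the Borel--Cantelli lemma, $Z_{s,t}$ is positive and satisfies (b) with $C=2$ for all sufficiently short dyadic intervals $[s,t]\subset[0,T]$. Any interval in $[0,T]$ with dyadic endpoints is a finite union of such intervals, with a bounded number of each length. Now (a) and the semigroup property of $p$ give positivity and (b) in general.
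\end{proof}

\section{A lower bound for Gaussian averages}\label{sec:avg}

The following is the main step in the proof of Theorem \ref{th:uc}.

\begin{proposition}\label{pr:avg}
With probability one, for every compact $J\subset(0,\infty)$ there exists $h_*>0$ such that
\[
P_h(w(t)^2)(x)\ge\exp\big(-|\log h|^{10}\big)\qquad\text{for all $t\in J$, $x\in\T$, and $0<h\le h_*$.}
\]
\end{proposition}

\subsection{Hermite coordinates}

Let $\gamma$ be the standard normal law on $\R$, and let $H_0,H_1,\ldots$ be the Hermite polynomials, orthonormal in $L^2(\gamma)$. The Mehler semigroup
\[
U_\tau f(y)=\int f\big(\e^{-\tau}y+\sqrt{1-\e^{-2\tau}}\,\xi\big)\,\gamma(\d\xi)
\]
satisfies $U_\tau H_k=\e^{-k\tau}H_k$. We need the classical estimate \cite[\S8.91]{Szego}
\begin{equation}\label{herm}
\sup_{y\in\R}|H_k(y)|\,\e^{-y^2/4}\le C(k+1)^{-1/12}.
\end{equation}

Fix a non-random center $(T,x_0)$. For $t<T$ write $h=T-t$, and define
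\[
X_k(t)=\int w\big(t,x_0+\sqrt{2h}\,y\big)H_k(y)\,\gamma(\d y).
\]
With $|\cdot|$ denoting the $\ell^2$ norm, Parseval's identity reads $|X(t)|^2=P_h(w(t)^2)(x_0)$.

\begin{lemma}\label{lem:X}
While $h\le1$,
\[
\d X_k=\Big(-\frac k2X_k+F_k\Big)\frac{\d t}h+\d M_k,
\]
where $|F|\le Lh|X|$, and the $M_k$ are continuous local martingales with
\[
\d\langle M_k\rangle\le C(k+1)^{-1/6}|X|^2\,\frac{\d t}{h}.
\]
\end{lemma}

\begin{proof}
Take $x_0=0$. Then $X_k=\int_\T w\varphi_k$, where $\varphi_k$ is the periodization of $H_k(x/\sqrt{2h})G_h(x)$. The function $h^{-k/2}\varphi_k$ is a constant multiple of $\partial_x^kp_{T-t}$, so it solves the backward heat equation. The weak form of \eqref{w} gives the stated equation, with
\[
F_k=h\int_\T cw\varphi_k,\qquad\d\langle M_k\rangle=\int_\T g^2w^2\varphi_k^2\,\d x\,\d t.
\]
The bound on $F$ is Parseval's identity. For $|x|\le1$ and $h\le1$ we have $\sum_n\e^{-(x+2n)^2/(8h)}\le C\e^{-x^2/(8h)}$. Hence \eqref{herm} implies that $\varphi_k^2\le C(k+1)^{-1/6}h^{-1/2}p_h$, which gives the bound on $\langle M_k\rangle$.
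\end{proof}

\subsection{An invariant cone}

For an integer $N\ge2$, put $\mu=\frac N2+\frac14$ and $d_k=|\mu-\frac k2|$, so that $d_k\ge\frac14$. Define
\[
A=h^{-2\mu}\sum_{k\le N}\frac{X_k^2}{d_k},\qquad B=h^{-2\mu}\sum_{k>N}\frac{X_k^2}{d_k}.
\]
The weights $1/d_k$ make the It\^o correction of $B$ finite. In fact they make it small, because
\[
\delta:=\sum_{k\ge0}\frac{(k+1)^{-1/6}}{d_k}\le CN^{-1/6}\log N.
\]

\begin{lemma}\label{lem:cone}
There exist $\tau_0\in(0,\frac13)$ and $N_0$, depending only on $L$, with the following property. Let $N\ge N_0$, $K\ge1$, and $0<\eps<T-t_0\le3\tau_0$. Let $\mathcal A\in\F_{t_0}$ be an event on which $B(t_0)\le\frac12A(t_0)$ and $\sum_{k\le N}X_k(t_0)^2\ge1/K$. Then
\[
\P\Big(\mathcal A,\ \sup_{[t_0,T]\times\T}|w|<K,\ \min_{t_0\le t\le T-\eps}|X(t)|^2<\frac{\eps^{2\mu}}{20\mu K}\Big)\le(2+\theta D)\,\e^{-\theta/2},
\]
where $\theta=N^{1/7}$ and $D=2\mu|\log\eps|+\log(7\mu K^3)$.
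\end{lemma}

\begin{proof}
We may condition on $\mathcal A\cap\{\sup|w(t_0)|<K\}$. Let $S_-=h^{-2\mu}\sum_{k\le N}X_k^2$, $S_+=h^{-2\mu}\sum_{k>N}X_k^2$, and $S=S_-+S_+$. Put $\eta=\tau_0+\delta$. By It\^o's formula and Lemma \ref{lem:X},
\[
\d A=(2S_-+O(\eta)S)\frac{\d t}h+\d M^A,\qquad\d B=(-2S_++O(\eta)S)\frac{\d t}h+\d M^B .
\]
The error terms collect the contributions of $F$ and the It\^o corrections, with constants that depend only on $L$. The Kunita--Watanabe and Cauchy--Schwarz inequalities give
\[
\d\langle M^A\rangle\le Ch^{-4\mu}\Big(\sum_{k\le N}\frac{|X_k|(k+1)^{-1/12}}{d_k}\Big)^2|X|^2\frac{\d t}h\le C\delta AS\frac{\d t}h ,
\]
and likewise $\d\langle M^B\rangle\le C\delta BS\,\d t/h$. The same estimates justify the passage from partial sums to $B$.

Define $R=B/A$ and $\Theta=\log A-R$, and introduce the clock $\Xi(t)=\int_{t_0}^tS/(Ah)$. Let $\zeta$ be the first time after $t_0$ at which
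\[
R=1,\quad\text{or}\quad\Theta=\Theta(t_0)-1,\quad\text{or}\quad\sup_\T|w|=K,\quad\text{or}\quad t=T-\eps.
\]
Since $d_k\le\mu$ for $k\le N$, we have $A(t_0)\ge1/(\mu K)$. Thus, on $[t_0,\zeta]$,
\begin{equation}\label{Abd}
\frac{\e^{-3/2}}{\mu K}\le A\le4\eps^{-2\mu}K^2,\qquad\Theta-\Theta(t_0)\le D.
\end{equation}
On that interval, It\^o's formula shows that the drifts of $\log A$ and of $R$ are respectively
\[
\Big(\frac{2S_-}{S}+O(\eta)\Big)\d\Xi\qquad\text{and}\qquad\Big(-\frac{2S_++2RS_-}{S}+O(\eta)\Big)\d\Xi .
\]
The brackets of $R$ and $\Theta$ grow at rate at most $C\delta\,\d\Xi$. Choose $\tau_0$ and $N_0$ so that both $O(\eta)$ terms are at most $\frac14$ in absolute value, and $C\delta\le1/\theta$. Then the drift of $\Theta$ is at least $\d\Xi$, and the drift of $R$ is at most $(\frac14-2R)\,\d\Xi$. This has three consequences.

First, $\E\,\Xi(\zeta)\le D$, by \eqref{Abd} and optional stopping.

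Second, $\e^{-\theta\Theta}$ is a supermartingale up to time $\zeta$. Hence
\[
\P\{\Theta(\zeta)=\Theta(t_0)-1\}\le\e^{-\theta}.
\]

Third, the drift of $\e^{\theta R}$ is at most $\theta\e^{\theta R}(\frac34-2R)\,\d\Xi\le\theta\e^{\theta/2}\,\d\Xi$. Since $R(t_0)\le\frac12$,
\[
\P\{R(\zeta)=1\}\le\e^{-\theta}\,\E\,\e^{\theta R(\zeta)}\le(1+\theta D)\,\e^{-\theta/2}.
\]

Outside these two exceptional events, $\sup|w|<K$ forces $\zeta=T-\eps$. In that case $|X|^2=h^{2\mu}S\ge\eps^{2\mu}A/4$ throughout, and \eqref{Abd} completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{pr:avg}}

Fix $t_0>0$, $\tau\in(0,\tau_0]$, and $K\ge1$. Let $\mathcal A_K$ be the event that
\[
\|w(t_0)\|_{C^{1/4}}\le K\qquad\text{and}\qquad\inf_{x\in\T,\ \tau\le h\le3\tau}P_h(w(t_0)^2)(x)\ge2/K.
\]
These events increase a.s.\ to $\{w(t_0)\not\equiv0\}$ as $K\to\infty$.

Consider a center $(T,x_0)$ with $\tau\le T-t_0\le3\tau$. We first show that, on $\mathcal A_K$, the solution starts inside a cone. Let $f(y)=w(t_0,x_0+\sqrt{2(T-t_0)}\,y)$. H\"older continuity gives $\|f-U_{1/M}f\|_{L^2(\gamma)}\le CKM^{-1/8}$. Hence, for all large integers $M$,
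\[
\sum_{k>M}X_k(t_0)^2\le CK^2M^{-1/4},\qquad\sum_{k\le M}X_k(t_0)^2\ge1/K.
\]
For each fixed $k$, the sum of $1/d_k$ over $N\in[M,2M)$ is at most $C\log M$. Therefore the average of $B(t_0)/A(t_0)$ over these $N$ is at most $CK^3M^{-1/4}\log M$. If $M$ is large, then on $\mathcal A_K$ some $N\in[M,2M)$ satisfies the hypotheses of Lemma \ref{lem:cone}.

Take $\eps=2^{-n}$ and $M=\lceil|\log\eps|^8\rceil$, so that $\theta\ge|\log\eps|^{8/7}$. Sum the bound of Lemma \ref{lem:cone} over the $M$ possible values of $N$. On $\mathcal A_K\cap\{\sup_{[t_0,t_0+3\tau]\times\T}|w|<K\}$, and outside an event of probability $O(\eps^3)$, we obtain
\begin{equation}\label{net}
P_{T-t}(w(t)^2)(x_0)\ge\exp\big(-3|\log\eps|^9\big)\qquad\text{for all }t\in[t_0,T-\eps].
\end{equation}
There are $O(\eps^{-2})$ admissible centers whose coordinates lie in $\eps\Z$. Apply the Borel--Cantelli lemma and let $K\to\infty$. Almost surely on $\{w(t_0)\not\equiv0\}$, the bound \eqref{net} holds at all of these centers for all large $n$.

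Now let $t\in[t_0+\tau,t_0+2\tau]$, $x\in\T$, and $4\eps\le h<8\eps$. Choose such a center with $\eps\le T-t\le2\eps$ and $|x-x_0|\le\eps$. Then $G_{T-t}(\cdot-x_0)\le CG_h(\cdot-x)$, with a universal $C$. So \eqref{net} gives the conclusion of the proposition for $J=[t_0+\tau,t_0+2\tau]$, a.s.\ on $\{w(t_0)\not\equiv0\}$. In particular, $w(t)\not\equiv0$ for all $t\in J$.

This holds simultaneously for all rational $t_0>0$ and $\tau\le\tau_0$. By continuity, $w(t_0)\not\equiv0$ for all small $t_0$. Iteration shows that $w(t_0)\not\equiv0$ for every rational $t_0>0$. Finitely many of the resulting intervals cover any compact subset of $(0,\infty)$.\qed

\section{Blow-up, and proof of Theorem \ref{th:uc}}\label{sec:blowup}

The rest of the argument is deterministic. It rests on the fact that an approximate orbit of the Mehler semigroup decays either at an integer rate or extremely fast. In this section $\|\cdot\|$ is the norm of $L^2(\gamma)$.

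\begin{lemma}\label{lem:dich}
Let $\{f_s\}$ be a bounded family in $L^2(\gamma)$, and let $\kappa>0$. Suppose that, for all large $s$ and all $\tau>0$,
\[
\|f_{s+\tau}-U_\tau f_s\|\le C\e^{-\kappa s}\|f_s\|\qquad\text{and}\qquad\|f_s\|\ge\exp(-s^{11}).
\]
Then there exist an integer $k\ge0$ and $a\neq0$ such that $\e^{kn}f_n\to aH_k$ as $n\to\infty$ through the integers.
\end{lemma}

\begin{proof}
We first show that the decay is at most exponential. Fix a large integer $n$. Put $N=n^{12}$ and $\epsilon=C\e^{-\kappa n}$, so that $4\epsilon\le1/(\e N)$. Let $a_j$ be the norm of the projection of $f_{n+j/N}$ onto the span of $H_0,\ldots,H_{N-1}$, and let $b_j$ be the norm of the remainder. If $b_j>a_j$, then
\[
\|f_{n+(j+1)/N}\|\le\Big(\sqrt{(1+\e^{-2})/2}+\epsilon\Big)\|f_{n+j/N}\|\le0.9\,\|f_{n+j/N}\|.
\]
This cannot happen for every $j<N$, since it would give $\|f_{n+1}\|=O(0.9^{\,n^{12}})$. So $b_j\le a_j$ for some $j$. For any such $j$,
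\[
a_{j+1}\ge(\e^{-1+1/N}-2\epsilon)a_j\ge(\e^{-1}+2\epsilon)a_j\ge b_{j+1}.
\]
Thus $b_j\le a_j$ persists, and $a_{j+1}\ge a_j/\e$ from then on. Consequently,
\begin{equation}\label{finite}
\liminf_{m\to\infty}\e^{Nm}\|f_m\|>0.
\end{equation}

Next suppose that $\|f_m\|=O(\e^{-\alpha m})$, as is true for $\alpha=0$. Then
\[
f_{m+1}=U_1f_m+O(\e^{-(\alpha+\kappa)m}).
\]
For $k<\alpha+\kappa$, the increments of $\e^{km}\langle f_m,H_k\rangle$ are geometrically summable. On the span of the remaining $H_k$, the norm of $U_1$ is at most $\e^{-(\alpha+\kappa)}$. Hence there are numbers $c_k$ such that
\[
f_m=\sum_{k<\alpha+\kappa}c_k\e^{-km}H_k+O(m\e^{-(\alpha+\kappa)m}).
\]
If some $c_k$ is nonzero, the least such $k$ proves the lemma. Otherwise, repeat the argument with $\alpha+\kappa/2$ in place of $\alpha$. By \eqref{finite}, this can be done only finitely many times.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:uc}]
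Fix a realization for which \eqref{mvp} and Proposition \ref{pr:avg} hold, and fix any $(t,x)$ with $t>0$. Define
\[
f_s(y)=w\big(t-\e^{-2s},\,x+\sqrt2\,\e^{-s}y\big).
\]
In these variables \eqref{mvp} becomes $|f_{s+\tau}-U_\tau f_s|\le C\e^{-2s/5}U_\tau|f_s|$, and Proposition \ref{pr:avg} gives $\|f_s\|^2\ge\exp(-(2s)^{10})$ for large $s$. So Lemma \ref{lem:dich} applies. Let $k$ be the resulting integer, and set
\[
w_n(s,y)=\e^{kn}w(t+\e^{-2n}s,\,x+\e^{-n}y).
\]
Since $H_k(y)$ is a multiple of $Q_k(-1,\sqrt2y)$, there exists $a\ne0$ such that $w_n(-1,\cdot)\to aQ_k(-1,\cdot)$ in $L^2(G_1(y)\,\d y)$.

For $|s|\le\frac12$ and $|y|\le1$, \eqref{mvp} gives
\[
|w_n(s,y)-G_{1+s}*w_n(-1,\cdot)(y)|\le C\e^{-2n/5}\,G_{1+s}*|w_n(-1,\cdot)|(y).
\]
Because $1+s\le\frac32<2$, the integrals $\int G_{1+s}(y-z)^2/G_1(z)\,\d z$ are uniformly bounded. By the Cauchy--Schwarz inequality, $w_n$ converges uniformly on this box to $aG_{1+s}*Q_k(-1,\cdot)=aQ_k(s,\cdot)$.

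Given a small $(s,y)\neq(0,0)$, choose the largest $n$ with $|s|^{1/2}+|y|\le\e^{-n}/2$. Then $(\e^{2n}s,\e^ny)$ lies in the box, and $\e^{-n}$ is comparable to $|s|^{1/2}+|y|$. The theorem follows from the homogeneity of $Q_k$.
\end{proof}

\section{Proof of Theorem \ref{th:sturm}}\label{sec:sturm}

By Theorem \ref{th:uc}, the zeros of $w(t,\cdot)$ are isolated when $t>0$, so $\cN(t)<\infty$. It remains to compare different times. We adapt the classical argument with nodal curves \cite{Matano}, and replace the maximum principle by optional stopping. The realization of the noise is fixed throughout.

Let $\rho$ solve \eqref{w} with initial function $1$. By Proposition \ref{pr:Z} and continuity, $\rho$ is strictly positive. The function $\bar w=w/\rho$ is continuous, and has the same zeros as $w$.

\begin{lemma}\label{lem:mart}
For every dyadic $t>0$ and every $x\in\R$, there is a continuous real-valued process $\{\xi_s\}_{0\le s\le t}$, on an auxiliary probability space, such that $\xi_t=x$ and $\bar w(s,\xi_s)$ is a bounded martingale as $s$ decreases.
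\end{lemma}

\begin{proof}
For dyadic $s<r\le t$, let $q_{s,r}(z,y)=Z_{s,r}(z,y)\rho(s,y)/\rho(r,z)$. By Proposition \ref{pr:Z}, these are probability densities in $y$ that satisfy the Chapman--Kolmogorov equations. Moreover, $\bar w(r)=q_{s,r}\bar w(s)$ and $q_{s,r}(z,y)\le Cp_{r-s}(z-y)$. They define a Markov process on $\T$ that runs backward through dyadic times. Its increments have fourth moments $O((r-s)^2)$, so it extends continuously to all times. The martingale property extends by bounded convergence. Lift the paths to $\R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:sturm}]
Let $0\le s<t$, and suppose first that $t$ is dyadic and $n=\cN(t)\ge1$. List the zeros of $\bar w(t,\cdot)$ on $\R$ in increasing order as $y_i$, so that $y_{i+n}=y_i+2$. Choose $x_i\in(y_i,y_{i+1})$ periodically. There is a continuous path $\eta_i:[s,t]\to\R$, with $\eta_i(t)=x_i$, along which $\bar w$ does not vanish. Otherwise we could stop the martingale of Lemma \ref{lem:mart} at its first zero, and conclude that $\bar w(t,x_i)=0$. We may take $\eta_{i+n}=\eta_i+2$.

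We claim that $\eta_{i-1}<\eta_i$ on $[s,t]$, and that $\bar w(s,\cdot)$ has a zero between $\eta_{i-1}(s)$ and $\eta_i(s)$. This is clear when $\bar w$ has opposite signs on the two paths. Suppose that it is, say, positive on both. Start $\xi$ at $(t,y_i)$, and stop it when it meets either path or reaches time $s$. If the claim were false, $\bar w$ would be strictly positive at the stopping position. This contradicts $\bar w(t,y_i)=0$. The claim follows, and it shows that $\cN(s)\ge\cN(t)$.

Now let $t>s$ be arbitrary, and let $x$ be a zero of $w(t,\cdot)$ of order $k$. By Theorem \ref{th:uc}, $h^{-k/2}w(t-h,x+\sqrt h\,y)$ converges locally uniformly to $aQ_k(-1,y)$ as $h\downarrow0$. The limit changes sign $k$ times. So, for small $h$, $w(t-h,\cdot)$ has at least $k$ zeros within $O(\sqrt h)$ of $x$. Choose $h$ small, with $t-h$ dyadic and larger than $s$. Then
\[
\sum_xk(t,x)\le\cN(t-h)\le\cN(s).
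\]
Finally, $\cN$ drops strictly at each time that carries a zero of order at least two. There are at most $\cN(t_0/2)$ such times in $[t_0,\infty)$.
\end{proof}

\section{Proof of Theorem \ref{th:flat}}\label{sec:flat}

Part (a) combines \eqref{sb} with a net argument of the kind used in \cite{CR}. Fix a compact $J\subset(0,\infty)$, and let $\psi_0(\eps)=(\eps/|\log\eps|)^{1/4}$.

\begin{lemma}\label{lem:one}
For every $\chi>0$, uniformly in $(t,x)\in J\times\T$ as $\eps\downarrow0$,
\[
\P\Big\{\sup_{s\le\eps}|u(t+s,x)-u(t,x)|<\chi^{1/4}|\sigma(u(t,x))|\psi_0(\eps)-\eps^{3/10}\Big\}\le\eps^{\lambda_0/\chi+o(1)}.
\]
\end{lemma}

\begin{proof}
Let $V'(s)=\int_{(t,t+s)\times\T}p_{t+s-r}(x-y)W(\d r\,\d y)$. This is a copy of $V(\cdot,x)$ that is independent of $\F_t$. Put
\[
\mathcal E(s)=u(t+s,x)-P_su(t)(x)-\sigma(u(t,x))V'(s).
\]
The Burkholder--Davis--Gundy inequality and the increment bounds for $u$ give
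\[
\|\mathcal E(s)\|_m^2\le Cs^2+C\int_0^s\!\!\int_\T p_{s-r}(y)^2(r^{1/2}+|y|)\,\d y\,\d r\le Cs.
\]
Each of the three terms of $\mathcal E$ has increments $O(|s-s'|^{1/4})$ in $L^m(\Omega)$. Interpolating, we get $\|\mathcal E(s)-\mathcal E(s')\|_m\le C\eps^{1/3}|s-s'|^{1/12}$ on $[0,\eps]$. By Kolmogorov's theorem, $\P\{\sup_{s\le\eps}|\mathcal E(s)|>\eps^{3/10}\}$ decays faster than every power of $\eps$.

Given $\F_t$, the process $u(t+s,x)-u(t,x)-\mathcal E(s)$ is a deterministic shift of $\sigma(u(t,x))V'(s)$. Anderson's inequality \cite{Anderson} says that shifting a centered Gaussian process does not increase the probability of a centered ball. The lemma therefore follows from \eqref{sb}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:flat}]
Fix $\chi<2\lambda_0/3$ and $q\in(0,1)$, and choose $\eta>0$ with $\frac32(1+\eta)<\lambda_0/\chi$. For $\eps=q^n$, take a grid in $J\times\T$ of mesh $\eps^{1+\eta}$ in time and $\eps^{(1+\eta)/2}$ in space. It has $O(\eps^{-3(1+\eta)/2})$ points. By the Borel--Cantelli lemma, for large $n$ the event in Lemma \ref{lem:one} occurs at no grid point. By H\"older continuity, moving to the nearest grid point changes the increments of $u$ by $o(\psi_0(\eps))$, and changes $\sigma(u)$ by $o(1)$. Monotonicity in $\eps$ now shows that the lower limit in (a) is at least $(q\chi)^{1/4}|\sigma(u(t,x))|$ throughout $J\times\T$. Let $q\uparrow1$ and $\chi\uparrow2\lambda_0/3$ to obtain (a).

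If $\sigma(u(t,x))\ne0$, then (b) follows from (a) and the H\"older continuity of $u$. For the other points, apply Theorem \ref{th:uc} to each of the countably many constant solutions $v$ whose value is a zero of $\sigma$. Where $u=v$, the limit in (b) equals $k(t,x)\ge1$.
\end{proof}

\section{Proof of Theorem \ref{th:chung}}\label{sec:chung}

Let $\psi(\eps)=(\eps/\log|\log\eps|)^{1/4}$. According to \cite[Corollary 3.2]{KKM}, almost surely,
\[
\sup_{\T}|u(t)-P_tu_0-\sigma(u_0)V(t)|=O(t^{1/2}|\log t|)\qquad\text{as }t\downarrow0.
\]
Also, $P_tu_0-u_0=O(t^{1/2})$. So it suffices to prove the theorem for $V$.

Let $\ell_j=2^{-\lfloor j\log^2j\rfloor}$, so that $\ell_{j+1}/\ell_j=2^{-(1+o(1))\log^2j}$. Let $\cD_j$ be the partition of $\T$ into dyadic arcs of length $\ell_j$, and write $|\cdot|$ for Lebesgue measure. Define
\[
m_j(x)=\inf_{\ell_{j+1}^2\le\eps\le\ell_j^2}\ \frac1{\psi(\eps)}\sup_{t\le\eps}|V(t,x)|.
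\]
The lower limit in the theorem is $\liminf_jm_j(x)$. For $a>0$, let $S_j(a)$ be the union of those arcs of $\cD_{j+2}$ whose left endpoint satisfies $m_j\le a$.

\begin{lemma}\label{lem:equi}
Almost surely, the largest oscillation of $m_j$ over an arc of $\cD_{j+2}$ tends to zero, and for every $a>0$,
\[
|S_j(a)\cap I|=j^{-\lambda_0/a^4+o(1)}|I|\qquad\text{uniformly in }I\in\cD_{j-2}.
\]
\end{lemma}

\begin{proof}
By Dudley's entropy bound \cite{Ledoux}, $V$ has spatial modulus of continuity $O(\sqrt{r|\log r|})$, uniformly for $t\le1$. So the oscillation is $O(j^2(\ell_{j+2}/\ell_{j+1})^{1/2})$, which tends to zero.

Next, $\P\{m_j(x)\le a\}=j^{-\lambda_0/a^4+o(1)}$. The lower bound is \eqref{sb} with $\eps=\ell_j^2$. For the upper bound, apply \eqref{sb} along $O(\log^2j)$ values of $\eps$ that form a geometric progression with ratio close to one.

Let $\varphi$ be a bounded Lipschitz function and $I\in\cD_{j-2}$, and put $\Phi_I=|I|^{-1}\int_I\varphi(m_j(x))\,\d x$. Shifting $\dot W$ by $f\in L^2$ changes $V$ by the solution $y$ of $\partial_ty=\partial_x^2y+f$, $y(0)=0$. Multiplying this equation by $\partial_ty$ gives $\|\partial_ty\|_{L^2}\le\|f\|_{L^2}$. Hence
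\[
\int_\T\sup_{t\le\ell_j^2}y(t,x)^2\,\d x\le\ell_j^2\|f\|_{L^2}^2.
\]
Thus $\Phi_I$ is a Lipschitz function of the noise, and the square of its Lipschitz constant is at most
\[
\frac{C\ell_j^2}{\ell_{j-2}\,\psi(\ell_{j+1}^2)^2}=2^{-(1+o(1))\log^2j}.
\]
Gaussian concentration \cite{Ledoux} and the Borel--Cantelli lemma show that a.s., for all large $j$ and all $I\in\cD_{j-2}$, we have $|\Phi_I-\E\Phi_I|\le2^{-(\log^2j)/4}$. This error is smaller than every power of $j$. To finish, bound the indicator of $[0,a]$ above and below by functions $\varphi$ from a countable family, and use the oscillation bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:chung}]
We use a sieve in the manner of Peres and Schlag \cite{PS}. Fix a realization for which Lemma \ref{lem:equi} holds. Fix $\chi$, a dyadic arc $I'$ whose closure lies in $I$, and a set $F$ of Hausdorff dimension less than one. It suffices to find $x\in\overline{I'}\setminus F$ with $\liminf_jm_j(x)=\chi^{1/4}$.

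Choose $\alpha\in(\dim F,1)$, and arcs $O_i$ of positive length that cover each point of $F$ infinitely often and satisfy $\sum_i|O_i|^\alpha\le1$. Let $F_j$ be the union of the arcs of $\cD_{j+2}$ whose closures meet some $O_i$ with $\ell_{j+1}<|O_i|\le\ell_j$. Then $|F_j|\le C\ell_j^{1-\alpha}$, which decays faster than exponentially in $j$.

Choose $a_r<a_r'$ with $a_r\uparrow\chi^{1/4}$ and $a_r'\downarrow\chi^{1/4}$. When $\chi=0$ take $a_r=0$ and $S_j(0)=\varnothing$. When $\chi=\infty$ take $a_r'=\infty$ and $S_j(\infty)=\T$. Choose $\nu_r$ strictly between $\lambda_0/(a_r')^4$ and $\lambda_0/a_r^4$. We select integers $j_1,j_2,\ldots$ successively, with $j_{r+1}>j_r+10$, and put $\kappa_r=j_r^{-\nu_r}$. By Lemma \ref{lem:equi}, we can take $j_r$ so large that $\kappa_r\le\frac12$ and:
\begin{enumerate}
\item[(i)] $S_j(a_r)$ has density at most $\kappa_r/100$ in each arc of $\cD_{j-2}$, for all $j\ge j_r-4$;
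\item[(ii)] $S_{j_r}(a_r')$ has density at least $2\kappa_r$ in each arc of $\cD_{j_r-2}$;
\item[(iii)] $|F_j|\le(\kappa_r/100)\,2^{-j}\kappa_1\cdots\kappa_r|I'|$, for all $j\ge j_r-4$.
\end{enumerate}
We also require that $I'$ be a union of arcs of $\cD_{j_1-6}$.

Set $E_j=I'$ for $j<j_1-4$. For $j_r-4\le j<j_{r+1}-4$, obtain $E_j$ from $E_{j-1}$ by removing $S_j(a_r)\cup F_j$. When $j=j_r$, intersect the result with $S_j(a_r')$ as well. We prove by induction that
\begin{equation}\label{sieve}
|E_j|\ge\tfrac12|E_{j-1}|\quad\text{if }j\ne j_r,\qquad|E_j|\ge\kappa_r|E_{j-1}|\quad\text{if }j=j_r.
\end{equation}
Suppose that \eqref{sieve} holds before step $j$. The set $E_{j-4}$ is a union of arcs of $\cD_{j-2}$, and $|E_{j-4}|\ge2^{-j}\kappa_1\cdots\kappa_r|I'|$. So (i) and (iii) give
\[
|E_{j-4}\cap(S_j(a_r)\cup F_j)|\le\tfrac1{50}\kappa_r|E_{j-4}|.
\]
If $j\ne j_r$, then $|E_{j-4}|\le8\kappa_r^{-1}|E_{j-1}|$, and \eqref{sieve} follows. If $j=j_r$, use (ii), together with the last display at steps $j-3,\ldots,j$. Since $|E_{j-7}|\le8|E_{j-4}|$, we obtain
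\[
|E_j|\ge\big(2-\tfrac{32}{50}\big)\kappa_r|E_{j-4}|\ge\kappa_r|E_{j-1}|.
\]
This proves \eqref{sieve}.

The sets $E_j$ are therefore nonempty and decreasing. Let $x$ belong to all of their closures. Then $x\notin F$, by the definition of $F_j$. By Lemma \ref{lem:equi}, $m_j(x)\ge a_r-o(1)$ for $j_r-4\le j<j_{r+1}-4$, while $m_{j_r}(x)\le a_r'+o(1)$. Hence $\liminf_jm_j(x)=\chi^{1/4}$.
\end{proof}

\end{document}
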